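\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\eps}{\varepsilon}

\title{Giant components of random algebraic curves in three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cL$ be a positive line bundle over a complex projective surface, and let $M$ be any closed connected oriented real hypersurface. A random section of $\cL^d$ vanishes on $M$ along a link, which is a real algebraic curve when $M$ is algebraic. We prove that for large $d$ this link has giant components. Their relative lengths converge to the Poisson--Dirichlet law, and each of them equidistributes in $M$. The same law governs the monodromy of the roots of a random polynomial depending on a real parameter. The proof combines Bergman kernel estimates with potential theory on a graph that records the reconnections of the curve.
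\end{abstract}

\tableofcontents

\section{Introduction}

Consider the polynomial
\begin{equation}\label{poly}
p(z,u)=\sum_{j,k=0}^d a_{jk}\sqrt{\tbinom dj\tbinom dk}\,z^ju^k
\end{equation}
with independent standard complex Gaussian coefficients. When $u$ runs once around $\R P^1$, the $d$ roots of $p(\cdot,u)$ trace a real algebraic curve in $\C P^1\times\R P^1$ and come back permuted.
\begin{center}\emph{How long are the connected components of a random real algebraic curve?}\end{center}

Counting problems are well understood. Kostlan \cite{Ko} and Shub and Smale \cite{SS} found the mean number of real roots of invariant random polynomials. Ancona \cite{An} estimated all the moments of the number of real zeros of a random section over a real Riemann surface, and limit theorems followed \cite{AL,AGLS}. Components of zero sets of positive dimension were counted by Gayet and Welschinger \cite{GW} and by Nazarov and Sodin \cite{NS}; see \cite{Lin} for knots. Such counts are governed by the small components and do not tell where the length lies.

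Large components have been studied in codimension one. Random plane curves satisfy the crossing estimates of critical percolation \cite{BG,BMW}, and Bargmann--Fock hypersurfaces in dimension at least three have an unbounded component \cite{DRRV}. These results use the sign of a function, which has no counterpart for curves in a three-manifold.

For such curves, also called vortex lines, physicists have expected very long components since Vachaspati and Vilenkin \cite{VV}. Nahum, Chalker, Serna, Ortu\~no and Somoza \cite{NCSOS} predicted that the long loops of three-dimensional loop ensembles follow a Poisson--Dirichlet law, and Taylor \cite{Ta} tested this numerically on random waves. Sheffield and Yadin \cite{SY} discuss the difficulties in a discrete model. We know of no earlier proof, for a Gaussian field in dimension three, that a single zero line carries a positive proportion of the length.

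\medskip
Let $X$ be a complex projective manifold and $(\cL,h)$ a Hermitian holomorphic line bundle with positive curvature $\omega=c_1(\cL,h)$. Lengths and volumes refer to the K\"ahler metric of $\omega$. Let $s$ be a standard Gaussian element of $H^0(X;\cL^d)$ for the $L^2$ product, as in \cite{SZ}. Throughout the paper, $M\subset X$ is a smooth closed connected oriented three-dimensional submanifold such that
\[
\xi=TM\cap iTM\quad\text{is a complex line at every point.}
\]
This condition is automatic when $X$ is a surface. For large $d$, the set $Z_s=M\cap\{s=0\}$ is almost surely an oriented link. Let $K_1,K_2,\dots$ be its components by decreasing length, and write $|K|$ for the length of $K$.

The Poisson--Dirichlet law $\mathrm{PD}(1)$ is the law of the decreasing rearrangement of $U_1$, $(1-U_1)U_2$, $(1-U_1)(1-U_2)U_3,\dots$, where the $U_i$ are independent and uniform on $[0,1]$.

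\begin{thm}\label{main}
As $d\to\infty$, we have $|Z_s|/d\to\frac43\Vol(M)$ in probability, and
\[
\Big(\frac{|K_1|}{|Z_s|},\frac{|K_2|}{|Z_s|},\dots\Big)\longrightarrow \mathrm{PD}(1)
\]
in law in $\ell^1$, the sequence being completed by zeros.
\end{thm}

Thus a bounded number of knots carry all but a small fraction of the length, and the limit depends on none of $X$, $\cL$, $h$ and $M$. For example, the probability that one knot has more than half of the length tends to $\log2$.

\paragraph*{Equidistribution}
Each giant component, taken by itself, fills the manifold.

\begin{thm}\label{equi}
For every $j\ge1$, every continuous function $\varphi$ and every continuous $1$-form $\beta$ on $M$,
\[
\frac1{|K_j|}\int_{K_j}\varphi\to\frac1{\Vol(M)}\int_M\varphi,
\qquad
\frac1{|K_j|}\int_{K_j}\beta\to\frac3{4\Vol(M)}\int_M\beta\wedge\omega
\]
in probability.
\end{thm}

Taking $\beta$ closed, we see that the real homology classes $[K_j]/d$ split the Poincar\'e dual of $c_1(\cL)|_M$ in Poisson--Dirichlet proportions.

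\begin{rem}
The complex line $\xi$ makes the zero lines advance in a definite direction at short distances, as vortex lines do in a magnetic field. The real locus of a real threefold has no such line. Hence our theorems do not cover the intersection of two real Kostlan surfaces in $\R P^3$, nor isotropic random waves.
\end{rem}

\paragraph*{Case of random polynomials}

\begin{cor}
Let $p$ be a complex Kostlan polynomial of degree $d$ on $\C^2$. The relative lengths of the components of the link $S^3\cap\{p=0\}$ converge in law to $\mathrm{PD}(1)$.
\end{cor}

\begin{cor}
The cycle lengths of the monodromy permutation of \eqref{poly} along $\R P^1$, divided by $d$ and arranged in decreasing order, converge in law to $\mathrm{PD}(1)$.
\end{cor}

The first corollary is the case $X=\C P^2$. For the second, take $X=\C P^1\times\C P^1$ and $\cL=\mathcal O(1,1)$. Apply Theorem \ref{equi} to the normalized length form $\beta$ of $\R P^1$, whose integral over a component is the length of the corresponding cycle.

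\paragraph*{Idea of the proof}
The implications are
\[
\text{Theorems \ref{good} and \ref{uniform}}\ \Rightarrow\ \text{Theorems \ref{main} and \ref{equi}}.
\]
\begin{enumerate}
\item A small local change of the section can reconnect two nearby arcs. We select many places where this happens. Conditionally on everything else, the choices between the two connections are independent fair coins. The link becomes a random decomposition of a directed graph into cycles.
\item The graph is locally connected, even after a bounded number of arcs are removed (Theorem \ref{good}). To find reconnections, we follow one zero along a path joining two independent sections. If the zero changes its origin on the way, a reconnection has taken place.
\item On such a graph, finitely many distant edges are joined according to an asymptotically uniform permutation (Theorem \ref{uniform}). This characterizes $\mathrm{PD}(1)$.
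\end{enumerate}

Step 2 borrows the Gaussian interpolation of Maurey and Pisier \cite{Pis} and the halving argument of Benjamini and Tassion \cite{BT}. Step 3 is closest to work on the interchange process, where Schramm \cite{Sch} obtained $\mathrm{PD}(1)$ on the complete graph, Elboim and Sly \cite{ES} found infinite cycles in dimension at least five, and Klippel \cite{Kl} recently obtained $\mathrm{PD}(1)$ at large times in dimension at least three. The determinant identity of Lemma \ref{det}, and the idea of controlling unmarked cycles by adding marks, appear in \cite{Kl}, which credits them to a 2026 preprint on the Heisenberg ferromagnet (its reference [32]). We end with an involution of Fomin \cite{Fo}. The versions we need are all proved below.

\paragraph*{Organization of the paper}
Section \ref{tools} contains the local estimates and Section \ref{graph} defines the graph. In Section \ref{proofs} we prove the main theorems, admitting Theorems \ref{good} and \ref{uniform}. These are proved in Sections \ref{recon} and \ref{cycles}.

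\section{Definitions and main tools}\label{tools}

\subsection{Framework}

Set $L=\sqrt{\pi d}$ and, from now on, multiply all distances by $L$. Then $M$ has volume of order $L^3$. Fix a maximal $1$-separated set $\cN\subset M$.

The constants $c,C>0$ do not depend on $L$ and may change from line to line. A quantity is \emph{negligible}, written $\negl$, if it is $O(L^{-A})$ for every $A$, uniformly in the choices involved. An event is negligible if its probability is. ``With high probability'' means with probability tending to one.

The \emph{chart} at $x\in M$ is a positively oriented system of normal coordinates $(z,t)\in\C\times\R$ on $B(x,L^{1/10})$, with $\xi_x=\C\times\{0\}$. We call $t$ the \emph{level}. The horizontal planes, with their complex structure, are $O(L^{-9/10})$-close to $\xi$. Let $D$ and $\bar D$ be the Chern covariant derivatives along $\partial_z$ and $\partial_{\bar z}$.

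\subsection{Bergman kernel}

The covariance of $s$ is the Bergman kernel $\mathcal K$, which we take with respect to the rescaled volume. With $n=\dim_\C X$, it has the following two properties.
\begin{itemize}
\item For every $j$, $|\nabla^j\mathcal K(x,y)|\le C_je^{-c\,\dist(x,y)}$; see \cite{MM}.
\item In normal coordinates at any point of $X$, with $\cL^d$ trivialized by radial parallel transport,
\[
\mathcal K(u,v)=\pi^{-n}e^{u\cdot\bar v-|u|^2/2-|v|^2/2}+O(1/L)
\]
in every $C^j$ norm on bounded sets, uniformly in the point; see \cite{DLM}.
\end{itemize}
Up to a constant factor, the local model of $s|_M$ is therefore
\begin{equation}\label{model}
e^{-(|z|^2+t^2)/2}\sum_{j,k\ge0}a_{jk}\frac{z^jt^k}{\sqrt{j!\,k!}}.
\end{equation}

\begin{lem}\label{density}
The following hold in any chart, for large $L$.
\begin{enumerate}
\item[(a)] Fix $N$ and $r>0$. The values of $(s,Ds,D^2s)$ at $N$ points at mutual distances at least $r$ have a joint density bounded in terms of $N$ and $r$.
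\item[(b)] Let $L^{-1/10}\le r\le1$. The values of $(s,Ds)$ at two points at distance at least $r$ have a joint density at most $Cr^{-24}$.
\end{enumerate}
\end{lem}

\begin{proof}
The operators $D$ of different charts agree up to a phase and an error $O(L^{-9/10})$. Polynomials in $(z,t)$ interpolate arbitrary $z$-derivatives at distinct points, so the vectors in (a) are nondegenerate for \eqref{model}. Groups of points that move far apart become independent. Compactness gives (a).

For (b), it remains to treat points $x,y$ at distance $\delta\in[r,1]$. Take an affine function $u$ of $(z,t)$ with $u(x)=0$, $u(y)=1$ and gradient $O(1/\delta)$. Products of $u^2$ and $(1-u)^2$ with affine functions interpolate unit data with coefficients $O(\delta^{-3})$. The covariance matrix is thus at least $c\delta^6$, which dominates the error $O(L^{-9/10})$. This bounds the density on $\C^4$.
\end{proof}

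\subsection{A field with finite range}

Let $(\log L)^2\le R\le L^{1/100}$; its value is fixed in Lemma \ref{cone}. Take a maximal $R$-separated set $\{x_i\}\subset M$, and let $Q_i$ be its Voronoi cells in $X$. Since $\mathcal K$ is a projection, a complex white noise $W$ gives
\[
s=\sum_i\sigma_i,\qquad \sigma_i=\int_{Q_i}\mathcal K(\cdot,y)\,W(dy),
\]
where the $\sigma_i$ are independent Gaussian holomorphic sections. Let $\chi_i$ be a cutoff on $M$ with bounded derivatives, equal to $1$ on $B(x_i,4R)$ and supported in $B(x_i,5R)$. Put
\[
f=\sum_i\chi_i\sigma_i .
\]
The restrictions of $f$ to sets at distance more than $10R$ are independent.

The set $Q_i$ is at distance at least $R$ from $M\setminus B(x_i,4R)$. So the covariances of $s-f$ and its derivatives are negligible, and Lemma \ref{density} also holds for $f$. By Gaussian tail bounds, outside a negligible event, $\|s-f\|_{C^3}\le L^{-100}$ and, in the charts,
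\begin{equation}\label{norms}
\|\chi_i\sigma_i\|_{C^3}\le\log L,\qquad \|\bar D(\chi_i\sigma_i)\|_{C^1}\le L^{-2/3}\qquad\text{for all }i.
\end{equation}
The supports have bounded overlap. Hence $\|f\|_{C^3}\le C\log L\le R$ and $\|\bar Df\|_{C^1}\le L^{-1/2}$.

To bound the probability that some derivatives of $f$ are small somewhere, we pass to the nearest point of a grid by \eqref{norms} and apply Lemma \ref{density}. We call this a \emph{grid estimate}.

Almost surely $f$ vanishes transversally, and its zero set $Z_f$ is an oriented link. A zero is \emph{critical} in a chart if $|Df|\le L^{-1/2}$ there. At the other zeros $|Df|>|\bar Df|$, so that $t$ is strictly increasing along $Z_f$.

\subsection{The cone property}

\begin{defn}
The field is \emph{tame} in a chart if \eqref{norms} holds and every oriented arc of $Z_f$ in the chart, running from $x$ to $y$, satisfies
\begin{equation}\label{eqcone}
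|y-x|\le R\,\big(t(y)-t(x)+R\big).
\end{equation}
\end{defn}

\begin{lem}\label{cone}
One can choose $R=L^{o(1)}$ so that, in any given chart, $f$ is tame outside a negligible event. The chart contains a critical zero with probability at most $L^{-1/6}$.
\end{lem}

\begin{proof}
Fix a small $a>0$ and an integer $N$. The following estimates are uniform in $R$.

A grid of mesh $L^{-1/2}$ has $O(L^{9/5})$ points in the chart. By a grid estimate, there are $N$ critical zeros at mutual distances at least $1$ with probability at most $L^{-N/5+o(1)}$. The case $N=1$ is the last assertion.

Put $\theta=L^{-a}$. Call an arc \emph{flat} if it runs from the centre of a unit ball to its boundary, inside the ball and inside a horizontal slab of thickness $\theta$. Such an arc lies within $2\theta$ of one of $L^C$ fixed horizontal discs of radius $2$. In a grid of mesh $\theta$ on this disc, count the $N$-tuples of points at mutual distances at least $1/(10N)$ where $|f|\le C\theta\log L$. A flat arc yields at least $c_N\theta^{-N}$ of them. By Lemma \ref{density}(a), their expected number is at most $C_N(\log L)^{2N}$. So a flat arc exists with probability at most $L^{C-aN+o(1)}$, with $C$ independent of $N$.

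Outside these two events, fewer than $N$ unit balls cover the critical zeros. Given an arc from $x$ to $y$, remove successively the part between its first entry into one of these balls and its last visit to the same ball. There remain at most $N$ arcs along which $t$ increases, separated by jumps of length at most $2$. Since there is no flat arc,
\[
t(y)-t(x)\ge\theta\,(|y-x|-3N)-2N.
\]
For large $L$ this gives \eqref{eqcone} with $L^a$ in place of $R$. As $N$ is arbitrary, the exceptional event is negligible for each fixed $a$. It stays negligible if $a=a(L)$ tends to $0$ slowly enough. Take $R=\max(L^{a(L)},(\log L)^2)$.
\end{proof}

We fix this $R$ for the rest of the paper.

\section{Switches and the reconnection graph}\label{graph}

\subsection{Switches}

Let $C_0$ be a large constant, chosen in the proof of Lemma \ref{contact}. Put
\[
\eps=R^{-C_0},\qquad\kappa=\eps^7,\qquad \eta\in[\kappa^{200}/2,\kappa^{200}]\ \text{ with }\ \pi/(2\eta)\in\mathbb N.
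\]
Let $\hat\sigma_i$ be independent copies of the $\sigma_i$ and set $\sigma_i'=\sigma_i\cos\eta+\hat\sigma_i\sin\eta$. The pair $(\sigma_i,\sigma'_i)$ is exchangeable.

The \emph{cell} of $i$ is $B_i=B(x_i,R^3)$. Almost surely $Z_f$ is transverse to $\partial B_i$. Its arcs in $B_i$ define a bijection from entrance points to exit points, the \emph{matching}. Replacing $\sigma_i$ by $\sigma'_i$ does not move these points. If it changes the matching by a transposition, the two arcs whose exits are exchanged are called \emph{special}.

Special arcs must meet the support of $\chi_i$. So, for a tame field, their entrances $y^-$ and exits $y^+$ satisfy
\begin{equation}\label{inout}
t(y^-)\le t(x_i)-R^2/2,\qquad t(y^+)\ge t(x_i)+R^2/2.
\end{equation}

Let $b_i$ be Bernoulli variables of parameter $R^{-10}$, independent of each other and of the sections. The index $i$ is \emph{selected} if $b_i=1$ and $b_j=0$ for all other $j$ with $\dist(x_i,x_j)\le3R^3$. This has probability between $R^{-10}/2$ and $R^{-10}$. Selected cells are disjoint.

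\begin{defn}
A \emph{switch} is a selected index $i$ such that replacing $\sigma_i$ by $\sigma_i'$ changes the matching of $B_i$ by a transposition. To \emph{flip} it is to exchange $\sigma_i$ and $\sigma_i'$.
\end{defn}

A flip preserves the probability measure and the set of switches. Let $\cG$ be the $\sigma$-algebra generated by the data $(\sigma_i,\sigma_i',b_i)$ after forgetting the order of the pair at each switch. Given $\cG$, these orders are independent fair coins.

\subsection{The graph}

Let $\Gamma$ be the directed graph whose vertices are the switches and whose edges are the arcs of $Z_f$ between consecutive special arcs. It is $\cG$-measurable as an abstract graph. Every vertex has two incoming and two outgoing edges.

Following $Z_f$ defines a permutation $\Pi$ of the edge set $E$. Given $\cG$, it pairs the incoming with the outgoing edges uniformly and independently at each vertex. We place each edge at the point $x_i$ of its head. Distances between edges, and membership in balls, refer to these points.

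Put $k=10^4$ and $\ell=\lfloor L^{1/20}\rfloor$. Let $w\to\infty$ with $w=L^{o(1)}$, and consider the following conditions.
\begin{itemize}
\item[(G1)] A unit ball contains at most two edges. Two edges with a common endpoint are at distance at most $w$.
\item[(G2)] Every directed path $e_0,\dots,e_j$ with $j\le\ell$ satisfies $\dist(e_0,e_j)\ge j$.
\end{itemize}
By (G2), closed directed paths have more than $\ell$ steps. In a ball of radius $r\le w^4$, call two edges related if one is reached from the other by at most $\ell$ steps of $\Pi$. By (G2), at most $2r$ steps then suffice, so this is an equivalence relation. Its classes are the \emph{passes} of the ball.
\begin{itemize}
\item[(G3)] For every $x\in\cN$, the ball $B(x,w)$ has more than $k$ passes. If at most $k$ passes of $B(x,w^2)$ are deleted, any two remaining edges in $B(x,3w)$ are joined by a sequence of remaining edges of $B(x,w^2)$, consecutive ones having a common endpoint.
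\end{itemize}

\begin{thm}\label{good}
There is $w=L^{o(1)}$, $w\to\infty$, such that with high probability (G1)--(G3) hold, every edge viewed as an arc stays within distance $w$ of its head, and every component of $Z_f$ without a special arc has diameter at most $2R^2$.
\end{thm}

\begin{thm}\label{uniform}
For each $L$, let $\Gamma$ be a deterministic directed graph with vertices in $M$ and all in- and out-degrees equal to two. Let $\Pi$ be its uniform random pairing. Assume that (G1) and (G2) hold, and that (G3) holds with high probability. Fix $q$, and let $a_1,\dots,a_q$ be edges at mutual distances at least $L^{1/2}$. Then the first-return permutation of $\Pi$ on $\{a_1,\dots,a_q\}$ converges in law to a uniform permutation.
\end{thm}

\section{Proof of the main theorems}\label{proofs}

\subsection{The total length}

A function $\psi$ on the unit tangent bundle of $M$ is integrated along a curve by evaluating it on the tangent direction. In the next lemma the arc length on the left is rescaled, while everything else refers to the original metric.

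\begin{lem}\label{lln}
For a continuous function $\varphi$ and a continuous $1$-form $\beta$, with $T$ the unit tangent of $Z_f$,
\[
L^{-3}\int_{Z_f}\varphi\to\frac4{3\pi}\int_M\varphi,\qquad
L^{-3}\int_{Z_f}\beta(T)\to\frac1\pi\int_M\beta\wedge\omega
\]
in probability. If a random subset of $M$ meets each unit ball with probability $o(1)$, uniformly, then the expected length of $Z_f$ in it is $o(L^3)$.
\end{lem}

\begin{proof}
The differential of \eqref{model} at the origin is $A\,dz+B\,dt$, with $A,B$ independent standard complex Gaussians, independent of the value. By the Kac--Rice formula \cite{AW}, the length density is
\[
\frac1\pi\E\big[|A|\sqrt{|A|^2+|B|^2}\big]=\frac1\pi\cdot2\cdot\frac23,
\]
because $|A|^2/(|A|^2+|B|^2)$ is uniform and independent of $|A|^2+|B|^2$. The mean current is vertical by symmetry, with density $\E|A|^2/\pi=1/\pi$. This gives the limits of the expectations.

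Along any sequence of centres, the length of $Z_f$ in a unit ball converges in law to that of the model, and its mean converges as well. These lengths are therefore uniformly integrable, which proves the last assertion. After truncation, the dependence range $10R$ bounds the variance of each integral by $O(R^3L^3)=o(L^6)$. Convergence in probability follows.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{equi}}

A grid estimate of mesh $L^{-4}$ shows that, with high probability, $|s|+|\nabla s|_\xi|\ge L^{-4}$ everywhere on $M$. The map $\nabla s|_\xi$ is complex linear, and $\|s-f\|_{C^3}\le L^{-100}$. The implicit function theorem then gives a diffeomorphism $Z_s\to Z_f$ that moves points and tangent directions by $o(1)$ and multiplies arc length by $1+o(1)$. So we may work with $Z_f$. The asymptotics of the total length follow from Lemma \ref{lln} and $L^2=\pi d$.

Remove from $Z_f$ the selected cells and the components without a special arc. A unit ball meets a selected cell with probability $O(R^{-4})$. The removed components are small by Theorem \ref{good}, and a small closed component contains a critical zero. By Lemmas \ref{cone} and \ref{lln}, the removed length is $o(L^3)$ in probability. Let $\mu$ be the normalized length measure on what remains. It is $\cG$-measurable, and so is the edge containing each of its points.

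Sample $q$ independent points from $\mu$. By Lemma \ref{lln} and Theorem \ref{good}, with high probability they lie on edges at mutual distances at least $L^{1/2}$. Moreover $\PP(\text{(G3)}\mid\cG)\to1$ in probability. Theorem \ref{uniform} holds for arbitrary sequences of graphs and edges, so it applies conditionally on $\cG$ and on the points. The partition of the $q$ points by components thus converges in law to the partition by the cycles of a uniform permutation.

By Kingman's continuity theorem for exchangeable partitions \cite[Chapters 2 and 3]{Pit}, the ranked $\mu$-masses of the components converge in law to $\mathrm{PD}(1)$ for the product topology. The limit has sum one, so the convergence holds in $\ell^1$. This proves Theorem \ref{main}.

Now let $\psi$ be $\varphi$ or $\beta(T)$, and put $\psi_0=\psi-\int\psi\,d\mu$. The case $q=2$ gives
\[
\E\Big[\sum_j\Big(\int_{K_j}\psi_0\,d\mu\Big)^2\ \Big|\ \cG\Big]
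=\frac12\Big(\int\psi_0\,d\mu\Big)^2+o(1)=o(1)
\]
in probability. For fixed $j$, the limit law of $\mu(K_j)$ has no atom at $0$. Hence the mean of $\psi$ on $K_j$ is $\int\psi\,d\mu+o(1)$, and Lemma \ref{lln} proves Theorem \ref{equi}. \qed

\section{Reconnections and proof of Theorem \ref{good}}\label{recon}

We work in one chart. A \emph{strand} is a component of $Z_f\cap\{t>-L^{1/20}\}$ in the chart that starts on the bottom level $t=-L^{1/20}$. It is labelled by its starting point.

Apart from these labels, all points considered below are within $L^{o(1)}$ of the origin. For a tame field, \eqref{eqcone} shows that such a zero lies either on a closed component of diameter at most $R^2$, or on a strand, which then goes on to level $L^{1/20}$.

\subsection{Small moves are simple}

The \emph{move at $i$} is the path $f_\theta$, $0\le\theta\le\eta$, obtained by replacing $\sigma_i$ with $\sigma_i\cos\theta+\hat\sigma_i\sin\theta$. It is \emph{simple} if the following two conditions hold.
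\begin{enumerate}
\item[(i)] The zero sets of $f_0$ and $f_\eta$ have no closed component in $B_i$, and their matchings are equal or differ by a transposition.
\item[(ii)] For every continuous path of zeros $y_\theta\in B_i$ with $|Df_\theta(y_\theta)|\ge\kappa$, either $y_0$ and $y_\eta$ lie on arcs with the same entrance, or both lie on special arcs.
\end{enumerate}

\begin{lem}\label{simple}
The move at $i$ fails to be simple with probability at most $R^C\eta\kappa^2$, where $C$ does not depend on $C_0$.
\end{lem}

\begin{proof}
Assume \eqref{norms}, also for $\hat\sigma_i$. Then $\|f_\theta-f\|_{C^3}\le R\eta/2$. Call a point of $B_i$ \emph{suspect} if $|f|+|Df|\le3R\eta$ there. At a zero of $f_\theta$ that is not suspect, $|Df_\theta|>|\bar Df_\theta|$. We exclude three events.
\begin{itemize}
\item One of $f_0,f_\eta$ has a critical zero. This has probability at most $2L^{-1/6}$.
\item There are two suspect points at distance at least $\kappa^7$. A grid estimate of mesh $\eta$, with Lemma \ref{density}(b), gives the bound $R^C\eta^{-6}\eta^8\kappa^{-168}$.
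\item Some suspect point has $|D^2f|\le\kappa$. The same grid gives the bound $R^C\eta^{-3}\eta^4\kappa^2$.
\end{itemize}
The sum is at most $R^C\eta\kappa^2$, since $L^{-o(1)}\le\eta\le\kappa^{200}$.

If the support of $\chi_i$ has no suspect point, the zero sets move by an isotopy fixed near $\partial B_i$, and the move is simple. Otherwise take such a point $x$, and let
\[
Q=\{|z-z(x)|\le\kappa^2,\ |t-t(x)|\le\kappa^6\}.
\]
This cylinder contains all suspect points in its interior. The commutator of $D$ and $\bar D$ is multiplication by a bounded function, so $\bar DDf(x)=O(R\eta)$. In the radial trivialization at $x$, Taylor's formula gives
\[
f_\theta=\tfrac12D^2f(x)\,(z-z(x))^2+O(R\kappa^6)\quad\text{on }Q.
\]
On the side of $Q$ the first term has modulus at least $\kappa^5/2$ and dominates. So $f_\theta$ has no zero there and has winding number two. Its zeros on the top and on the bottom are transverse and positive. Hence there are exactly two on each face.

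Outside $Q$, the zero sets move by an isotopy. For $\theta=0$ and $\theta=\eta$, the level increases along the zero set. Thus two distinct arcs of $B_i$ cross $Q$ from bottom to top, and only their pairing in $Q$ can change. This proves (i). Finally $|Df_\theta|\le CR\kappa^2<\kappa$ on $Q$, so the path in (ii) avoids $Q$ and follows the isotopy.
\end{proof}

\subsection{Forcing a switch between two colours}

Put $\Delta=R^4$. A \emph{time} is an element $\tau$ of $2\Delta\mathbb Z$. Let $\cF_\tau$ be generated by the data $(\sigma_i,\hat\sigma_i,b_i)$ of all indices except those in the chart with $t(x_i)>\tau$. The \emph{position} of a strand at time $\tau$ is the $z$-coordinate of its first point of level $\tau-\Delta$. It is $\cF_\tau$-measurable.

For a tame field, the switches of level at most $\tau-\Delta/2$, and the strands through them, are also determined by $\cF_\tau$. We treat them as $\cF_\tau$-measurable, which changes probabilities by negligible amounts. Strands are coloured through their labels, so a colouring still makes sense after the field is changed above level $\tau$.

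\begin{lem}\label{contact}
There is $p=R^{-C}$ with the following property. Let a set of red strands and a point $z_0$ be $\cF_\tau$-measurable. Let $\Omega\in\cF_\tau$ be an event on which a red and a non-red strand have positions within $R^7$ of $z_0$ at time $\tau$. Then there is an $\cF_\tau$-measurable index $i$ with
\begin{equation}\label{where}
|z(x_i)-z_0|\le3R^7,\qquad |t(x_i)-\tau-\Delta|\le6R,
\end{equation}
such that
\[
\PP(\Omega,\ i\text{ is a switch with exactly one red special arc})\ge p\,\PP(\Omega)-\negl.
\]
\end{lem}

\begin{proof}
Until the end of the proof, the constants $C$ do not depend on $C_0$. Condition on $\cF_\tau$. After discarding a negligible part of $\Omega$, the field is tame with conditional probability at least $1-1/L$.

Let $\Sigma$ be the disc $\{|z-z_0|\le2R^7,\ t=\tau+\Delta\}$, and let $I$ be the set of indices within $6R$ of it. Then $|I|\le R^C$. Near $\Sigma$, the field depends only on the $\sigma_i$ with $i\in I$. For $i\in I$, the field on $B_i$ and the selection of $i$ are independent of $\cF_\tau$.

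\emph{Step 1: a place where both colours are likely.} Condition further on all $\sigma_i$ with $i\notin I$. With probability at least $1/2$, the field is still tame with conditional probability at least $9/10$. Assume this.

For $y\in\Sigma$, let $\mathcal U_y$ be the event that \eqref{norms} holds for $i\in I$ and
\[
|f(y)|<\eps^3,\qquad|Df(y)|>\eps.
\]
Its probability is at least $c\eps^6$. On $\mathcal U_y$, the inverse function theorem gives a unique zero $\zeta_y$ in the horizontal disc of radius $\eps^{3/2}$ around $y$. Let $r(y)$ be the probability that $\mathcal U_y$ holds with $\zeta_y$ red, and $r'(y)$ the probability that it holds with $\zeta_y$ not red. Both functions are continuous, by dominated convergence.

A tame field has a red and a non-red zero in $\Sigma$, far from its boundary. By a grid estimate, $\Sigma$ contains a zero with $|Df|\le2\eps$ with probability at most $R^C\eps^2\le1/10$. If $y$ is within $\eps^3/(2R)$ of a zero in $\Sigma$ with $|Df|>2\eps$, then $\mathcal U_y$ holds and $\zeta_y$ is that zero. So the integrals of $r$ and $r'$ over $\Sigma$ are at least $c\eps^6/R^2$.

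For a suitable $C$, the closed sets $\{r\ge R^{-C}\eps^6\}$ and $\{r'\ge R^{-C}\eps^6\}$ are therefore nonempty and cover $\Sigma$. Since $\Sigma$ is connected, they have a common point $y$.

\emph{Step 2: two independent fields.} Let $\hat f$ be obtained by replacing $\sigma_i$ with $\hat\sigma_i$ for all $i\in I$. With probability at least $R^{-C}\eps^{12}$, both fields satisfy $\mathcal U_y$, and $\zeta_y$ is red for $f$ but not for $\hat f$. We require in addition that
\[
|Df(y)\cos\theta+D\hat f(y)\sin\theta|\ge\eps\quad\text{for all }\theta.
\]
By a grid of mesh $\eps$ in $\theta$, this fails together with $|f(y)|,|\hat f(y)|<\eps^3$ with probability at most $R^C\eps^{13}$. For large $C_0$, the resulting event $\mathcal A$ thus satisfies $\PP(\mathcal A\mid\cF_\tau)\ge R^{-C}\eps^{12}$.

\emph{Step 3: a path between them.} Replace each $\sigma_i$, $i\in I$, by $\sigma_i\cos\theta_i+\hat\sigma_i\sin\theta_i$. Increase the angles from $0$ to $\pi/2$ by steps of $\eta$, one index at a time, in cyclic order. This joins $f$ to $\hat f$ by at most $R^C/\eta$ moves. By rotation invariance, each of them has the same law given $\cF_\tau$ as the move at the corresponding index.

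The angles always differ by at most $\eta$. On $\mathcal A$, every intermediate field therefore has modulus at most $3\eps^3$ at $y$, and its derivative $D$ has modulus at least $\eps/2$ there. The zero $\zeta_y$ persists and moves continuously, and the derivative $D$ at this zero stays larger than $\eps/4\ge\kappa$ in modulus. So some move changes the colour of $\zeta_y$.

Suppose that this move is simple and that the fields at its two ends are tame. During the move, $\zeta_y$ either stays in the cell or does not move. Follow the zero set backwards from $\zeta_y$ in both fields. By (i) and (ii), either the two paths have the same origin, or both meet a special arc. The first case would preserve the colour. By \eqref{eqcone} and \eqref{inout}, a path going backwards from the entrance of a special arc never meets a special arc of this cell again. So the two entrances have the same colours in both fields. As the colour of $\zeta_y$ changes, exactly one entrance is red.

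\emph{Step 4: conclusion.} Let $\pi_i$ be the probability, given $\cF_\tau$, that the move at $i$ changes the matching by a transposition with exactly one red special arc. Step 3 and Lemma \ref{simple} give
\[
R^{-C}\eps^{12}\le\frac{R^C}\eta\Big(\max_{i\in I}\pi_i+R^C\eta\,\eps^{14}+\frac2L\Big).
\]
We now fix $C_0$ so large that this implies $\max_i\pi_i\ge\eta\eps^{13}$. Take a maximizing index. It is selected, independently of the sections, with probability at least $R^{-10}/2$.
\end{proof}

We next allow a few strands to be forbidden.

\begin{lem}\label{grey}
Colour the strands red, blue and grey in an $\cF_\tau$-measurable way, with at most $j\le k$ grey ones. Let $z_0$ be $\cF_\tau$-measurable. Suppose that on $\Omega\in\cF_\tau$ a red and a blue strand have positions within $(k+1-j)R^6$ of $z_0$ at time $\tau$. Then, with probability at least $(p/4)^{j+1}\PP(\Omega)-\negl$, the event $\Omega$ occurs and some switch between a red and a blue strand satisfies \eqref{where} for one of the times $\tau,\tau+2\Delta,\dots,\tau+2j\Delta$.
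\end{lem}

\begin{proof}
We use induction on $j$. Let $i$ be given by Lemma \ref{contact}. If the second special arc is blue on at least half of the event obtained there, we are done. This covers $j=0$.

Otherwise there is an event $\Omega_1\subset\Omega$ in $\cF_{\tau+2\Delta}$, of probability at least $\frac p2\PP(\Omega)-\negl$, on which $i$ is a switch between a red strand and a grey strand $g$. Positions move by at most $3R^5$ from one time to the next. So we may count $g$ as red and apply the induction hypothesis at time $\tau+2\Delta$. Let $\Omega_2\subset\Omega_1$ be the event that there is a later switch as in that hypothesis, between a blue strand and a strand that is red or equal to $g$. Then $\PP(\Omega_2)\ge(p/4)^j\PP(\Omega_1)-\negl$.

The index $i$ is $\cF_\tau$-measurable, so flipping it preserves the measure. The flip exchanges the continuations of its red and grey strands and changes no other connection. Hence it preserves $\Omega_2$ up to a negligible event. Of two configurations related by the flip, at least one has the required red--blue switch. This gives probability at least $\frac12\PP(\Omega_2)-\negl$.
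\end{proof}

\subsection{Local connectivity}

\begin{prop}\label{merge}
There is $C_1$ such that, for $R^{C_1}\le\rho\le L^{o(1)}$, the following holds with probability $1-O(L^{-4})$. More than $k$ strands meet $B(0,R^6)$. Whichever set of at most $k$ strands is removed, any two other strands meeting $B(0,\rho)$ are joined by a chain of remaining strands, consecutive ones sharing a switch in $B(0,R^2\rho)\cap\{t<-\rho\}$.
\end{prop}

\begin{proof}
We first show that, outside a negligible event,
\begin{equation}\label{dense}
\text{at each time, each disc of radius $R^5$ contains the positions of more than $k$ strands.}
\end{equation}
It suffices to treat polynomially many discs of radius $R^5/2$. Well inside such a disc, at level $\tau-\Delta$, take $\lceil R\rceil$ points at mutual distances at least $R^4$. For each of them, consider the event that there is a zero of this level within distance $1$ and no critical zero within distance $R^3$. By \eqref{model} and Lemma \ref{cone} its probability is at least $c$, and these events are independent. More than $k$ of them occur, except with probability $e^{-cR}$. The corresponding zeros are not on small closed components. By \eqref{eqcone} they lie on distinct strands, within $R^2$ of their positions. This proves \eqref{dense} and the first assertion.

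By the Kac--Rice formula and Markov's inequality, there are at most $L^5$ zeros on the bottom level, except with probability $O(L^{-4})$. There are then at most $L^{5k+1}$ choices of removed strands. It is enough to fix one choice, colour it grey, and show that failure is negligible.

A \emph{round} is a time interval of length $2(k+1)\Delta$. An \emph{epoch} consists of $\lceil R(p/4)^{-k-1}\rceil$ rounds, so its length $T$ satisfies $R^8\le T\le R^C$. Choose $C_1$ with $R^{C_1}\ge R^2T$. Take $N=\lceil R\rceil$ consecutive epochs $[\tau_j,\tau_{j+1}]$, with $\tau_N\in[-\rho-2\Delta,-\rho]$, and put
\[
\rho_j=5R\rho+10RT(N-j).
\]
Let $S_j$ be the set of non-grey strands whose position at time $\tau_j$ has modulus at most $\rho_j$. A strand moves by at most $2RT$ during an epoch. Hence $S_{j+1}\subset S_j$. By \eqref{eqcone}, $S_N$ contains all non-grey strands meeting $B(0,\rho)$. Divide $S_j$ into \emph{classes}, two strands being equivalent if a chain of non-grey strands joins them through switches in $B(0,R^2\rho)$ of level at most $\tau_j-\Delta/2$.

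Fix a class of $S_j$. Colour it red, and colour all other non-grey strands blue. Suppose that the class meets $S_{j+1}$ without containing it. Then, at the start of each round of the epoch, both colours have a position in the disc of radius $\rho_{j+1}+2RT$. By \eqref{dense} and connectedness, some point $z_0$ of this disc is within $R^6$ of both a red and a blue position.

Apply Lemma \ref{grey} in each round in which such a point exists and no switch has yet been found. The probability that the point exists in all rounds and that no switch is found is at most $e^{-R}+\negl$. The blue strand of a switch found in this way had a position of modulus at most $\rho_{j+1}+5RT$ at time $\tau_j$. So it belongs to another class of $S_j$.

Take a union bound over the classes. Outside a negligible event, either one class contains $S_{j+1}$, or every class meeting $S_{j+1}$ merges with another class of $S_j$. The numbers $n_j$ of classes thus satisfy $n_{j+1}\le\max(1,n_j/2)$. Since $n_0\le L^5$, we get $n_N\le1$.
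\end{proof}

\subsection{Proof of Theorem \ref{good}}

Put $w=R^{C_1+5}$. There are $O(L^3)$ charts centred on $\cN$. With high probability, in all of them, $f$ is tame and Proposition \ref{merge} holds for $\rho=R^{C_1}$ and for $\rho=4w$.

A zero that is not on a small closed component lies on a strand of a chart centred within distance $1$. By the case $\rho=R^{C_1}$, this strand has an earlier special arc within distance $2R^{C_1+2}$. By \eqref{eqcone}, the part of the strand in between has diameter $O(R^{C_1+3})$. This proves the two geometric assertions of the theorem. It also proves (G1), since the $x_i$ are $R$-separated.

A directed path with at most $\ell$ steps stays in one chart, because $\ell w=o(L^{1/10})$. By \eqref{eqcone} and \eqref{inout}, the level of the head of each edge exceeds that of its tail by at least $R^2-R$. This proves (G2).

It also shows that two edges in $B(x,w^4)$ are in the same pass exactly when they lie on the same strand of the chart at $x$. The first part of (G3) follows, as more than $k$ strands meet $B(x,R^6)$. For the second part, remove the strands of the deleted passes and apply Proposition \ref{merge} with $\rho=4w$. By \eqref{eqcone}, the edges used by the chain lie in $B(x,R^4w)\subset B(x,w^2)$. \qed

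\section{Long cycles and proof of Theorem \ref{uniform}}\label{cycles}

In this section $\Gamma$ is fixed. An \emph{arc} is a sequence $e,\Pi e,\dots,\Pi^je$. It \emph{goes through} the heads of all its edges but the last.

\subsection{A determinant identity}

A \emph{record} consists of sets $F\subset Y\subset E$ and of prescribed values of $\Pi$ on some edges of $F$, these values lying in $F$. Its \emph{event} is that $\Pi$ takes these values and that every cycle of $\Pi$ meets $Y$. We only consider records whose event is nonempty.

A prescribed value freezes the pairing at one vertex. Let $P$ be the transition matrix on $E$ that follows the pairing at frozen vertices and chooses a uniform outgoing edge at the others. It is doubly stochastic. For $a,b\in Y$, let $H(a,b)$ be the probability that this Markov chain, started at $a$, first returns to $Y$ at $b$.

\begin{lem}[compare {\cite[Lemma 2.3]{Kl}}]\label{det}
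Given the event of the record, the orbit of $a$ under $\Pi$ first returns to $Y$ at $b$ with probability $H(a,b)$.
\end{lem}

\begin{proof}
Condition only on the prescribed values, and view $\Pi$ as a matrix with mean $P$. Put $V=E\setminus Y$. Then $\det(I-\Pi_{VV})$ is the indicator that no cycle lies in $V$. Consider also
\[
\det\begin{pmatrix}I-\Pi_{VV}&-\Pi_{Vb}\\ \Pi_{aV}&\Pi_{ab}\end{pmatrix}.
\]
If a cycle lies in $V$, its rows sum to zero and the determinant vanishes. Otherwise it equals $\Pi_{ab}+\Pi_{aV}(I-\Pi_{VV})^{-1}\Pi_{Vb}$, the indicator of a first return at $b$.

Changing one pairing changes each of the two matrices by a matrix of rank at most one. So both determinants are affine in each coin, and their expectations are obtained by replacing $\Pi$ with $P$. The ratio of these expectations is $P_{ab}+P_{aV}(I-P_{VV})^{-1}P_{Vb}=H(a,b)$.
\end{proof}

\subsection{Estimates of the hitting probabilities}

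A set of edges is \emph{$j$-sparse} if it meets at most $j$ passes of each ball $B(x,w^4)$, $x\in\cN$. An edge is \emph{far} from $F$ if it is not within $2w^2$ steps of $\Pi$, forwards or backwards, of an edge of $F$.

\begin{lem}\label{hit}
Let $N\ge2$. Suppose that, for some $\Pi$ in the event of a record, (G3) holds, $F$ is $k$-sparse, and $Y$ contains $N$ edges far from $F$. If every directed path of positive length from $a$ to $b$ has at least $N$ steps, then
\[
H(a,b)\le w^CN^{-1/6}.
\]
\end{lem}

\begin{proof}
For $e\notin Y$, let $\phi(e)$ be the probability that the chain started at $e$ enters $Y$ at $b$. Put $\phi=0$ on $Y$. Since $P$ is doubly stochastic,
\[
\frac12\sum_{e,e'}P(e,e')\big(\phi(e)-\phi(e')\big)^2=\langle\phi,(I-P)\phi\rangle=\sum_{e\notin Y}\phi(e)P(e,b)\le1.
\]
For $x\in\cN$, let $\mathcal E_x^2$ be the part of the first sum with $e\in B(x,w^4)$. Then $\sum_x\mathcal E_x^2\le w^C$.

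By (G3), we can choose an edge $h_x\in B(x,w)$ whose pass in $B(x,w^4)$ avoids $F$. Apply (G3) after deleting the passes of $B(x,w^2)$ that meet $F$. Two edges outside $F$ with a common endpoint are joined, ignoring directions, by at most two transitions of probability at least $1/2$. Indeed, if the endpoint is frozen, its other two edges are in $F$ and are paired with each other. Consequently
\[
|\phi(h_x)-\phi(h_{x'})|\le w^C\mathcal E_x\qquad\text{whenever }\dist(x,x')\le10.
\]
Likewise, let $e$ be within distance $1$ of $x$. If its pass is not deleted, then $|\phi(e)-\phi(h_x)|\le w^C\mathcal E_x$. This is the case when $e$ is far from $F$. If its pass is deleted, an arc of at most $2w^2$ steps joins $e$ to $F$, so $|\phi(e)|\le w^C\mathcal E_x$.

On a closed connected three-manifold, the Sobolev inequality $\inf_{m\in\R}\|u-m\|_6\le C\|\nabla u\|_2$ is invariant under rescaling. Apply it to the interpolation of $x\mapsto\phi(h_x)$ by a partition of unity. We obtain $m_0\in\R$ with $\sum_x|\phi(h_x)-m_0|^6\le w^C$. Together with (G1), the local bounds give
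\begin{equation}\label{sob}
\sum_e\min\big(|\phi(e)-m_0|,|\phi(e)|\big)^6\le w^C,\qquad N|m_0|^6\le w^C.
\end{equation}
The second inequality comes from the far edges of $Y$, where $\phi$ vanishes.

Let $\lambda=H(a,b)>0$. Some successor of $a$ has $\phi\ge\lambda$. From it there is a directed path to $b$ whose edges before $b$ all satisfy $\phi\ge\lambda$. Otherwise, stopping the chain when it leaves $\{\phi\ge\lambda\}$ would give a starting value smaller than $\lambda$. Hence at least $N-1$ edges satisfy $\phi\ge\lambda$. By \eqref{sob}, either $\lambda\le2|m_0|$ or $(N-1)(\lambda/2)^6\le w^C$. Both cases give the result.
\end{proof}

The number $H(a,b)$ depends only on the record. So Lemma \ref{hit} applies during an exploration as soon as the revealed data are compatible with its hypotheses.

\subsection{Unmarked cycles are sparse}

For a set $A$ of edges, called \emph{marks}, let $U(A)$ be the union of the cycles of $\Pi$ that avoid $A$. Suppose that we reveal $U(A)$ with the values of $\Pi$ on it, together with some arcs starting at marks. This amounts to conditioning on the event of a record, with $F$ the set of revealed edges and $Y=F\cup A$.

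Put $m=\lceil L^{1/200}\rceil$.

\begin{lem}\label{sparse}
Let $A$ consist of $m$ edges, let $a\in A$, and let $\gamma$ be the arc from $a$ to the next mark. With high probability $U(A)\cup\gamma$ is $(k-1)$-sparse.
\end{lem}

\begin{proof}
Write $E\setminus A=\{u_1,\dots,u_n\}$ and $A_j=A\cup\{u_1,\dots,u_j\}$. Then $U(A_n)$ is empty, and $U(A_{j-1})\setminus U(A_j)$ is empty or is the cycle of $u_j$. Build $U(A)$ by adding these cycles for $j=n,\dots,1$, one edge at a time in their order, starting from $u_j$. Then add $\gamma$ in the same way. At each moment, the current set is the union of some $U(A_j)$ and of an arc that starts in $A_j$ and has no interior edge in $A_j$.

Suppose that the final set is not $(k-1)$-sparse, and let $F^*$ be the first set that is not. Then $F^*$ is $k$-sparse. It contains edges $e_1,\dots,e_k$ in distinct passes of some $B(x,w^4)$, where $e_k$ is the edge added last. Put $A'=A_j\cup\{e_1,\dots,e_k\}$. For $i<k$, the arc from $e_i$ to the next edge of $A'$ lies in $F^*$, ends at some $e_{i'}$, and has more than $\ell$ steps. Also $U(A')\subset F^*$.

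There are at most $L^{6+o(1)}$ choices of $j$, $x$, the edges $e_i$ and the map $i\mapsto i'$. Fix one. We bound the probability that (G3) holds, that the $k-1$ arcs have these lengths and endpoints, and that their union with $U(A')$ is $k$-sparse.

Reveal $U(A')$, then the arcs in turn. Pause after $\lfloor\ell/2\rfloor$ steps of the $i$-th arc. By (G2), every directed path from the current edge to $e_{i'}$ has at least $\ell/2$ steps, since $e_i$ and $e_{i'}$ are within distance $2w^4$. A mark of $A$ that is not far from the revealed set is within $2w^2$ steps of an end of a revealed arc. So at least $m/2$ marks are far. If the revealed data are compatible with our event, Lemmas \ref{det} and \ref{hit} show that the arc ends at $e_{i'}$ with conditional probability at most $w^Cm^{-1/6}$.

Multiplying over $i<k$ and summing over the choices gives $L^{6-(k-1)/1200+o(1)}$, which tends to zero.
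\end{proof}

\subsection{Proof of Theorem \ref{uniform}}

By (G3), every ball $B(x,w)$, $x\in\cN$, contains an edge. So we can complete $a_1,\dots,a_q$ to a set $A$ of $m$ edges at mutual distances at least $L^{1/2}$. By (G1) and (G2), every directed path of positive length between two marks, equal or not, has more than $\ell$ steps.

Let $\gamma_1$ and $\gamma_2$ be the arcs from $a_1$ and $a_2$ to the next marks. Consider the walk formed by the vertices that $\gamma_1$ goes through, and let $\Lambda$ be its chronological loop erasure. It is a directed path without repeated vertices and with at least $\ell-1$ edges. Let $S$ be the set of edges outside $\gamma_1\cup A$ that have an endpoint on $\Lambda$.

\emph{Step 1: if (G3) holds and $\gamma_1$ is $(k-1)$-sparse, then $|S|\ge\ell/w^C$.} The edges of $\Lambda$ form a subsequence of $\gamma_1$. Each jump in this subsequence skips a closed directed path, hence more than $\ell$ steps. A stretch of $10kw^2$ consecutive edges of $\Lambda$ lies in one ball $B(x,w^4)$. Two of its edges separated by a jump are in different passes: the forward arc between them is too long, and a short arc in the other direction would close a short directed path. So the stretch has fewer than $k-1$ jumps, and it contains an arc of $10w^2$ edges.

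Let $e$ be the middle edge of this arc, and take $x\in\cN$ within distance $1$ of $e$. The pass of $e$ in $B(x,w^2)$ is contained in the arc. Delete the other passes that meet $\gamma_1$. By (G3), the edge $e$ is joined to a remaining edge in another pass. The first edge of the joining sequence that leaves the pass of $e$ is not in $\gamma_1$ and has an endpoint on $\Lambda$. Using disjoint stretches and discarding the $m$ marks proves the claim.

\emph{Step 2: with high probability $\gamma_2$ goes through a vertex of $\Lambda$.} Reveal $\gamma_1$, which determines $S$, and then $U(A\cup S)$. This gives a record with
\[
F=\gamma_1\cup U(A\cup S),\qquad Y=F\cup A\cup S.
\]
Since $F\subset\gamma_1\cup U(A)$, it is $(k-1)$-sparse with high probability, by Lemma \ref{sparse}. All but $O(w^2)$ edges of $S$ are far from $F$. So Lemma \ref{hit} applies with $N=\lfloor\ell/w^C\rfloor$.

The orbit of $a_2$ first returns to $Y$ in $A$ or in $S$. By Lemma \ref{det}, the first case has probability at most
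\[
m\,w^C\ell^{-1/6}+o(1)=L^{1/200-1/120+o(1)}+o(1)=o(1).
\]
In the second case, $\gamma_2$ has an interior edge in $S$ and goes through a vertex of $\Lambda$.

\emph{Step 3: Fomin's involution.} On the event of Step 2, let $v$ be the first vertex along $\Lambda$ that $\gamma_2$ goes through. The two arcs use different incoming edges of $v$, so each goes through it exactly once. Cut them there as $\gamma_1=\alpha_1\beta_1$ and $\gamma_2=\alpha_2\beta_2$. Changing the pairing at $v$ turns them into $\alpha_1\beta_2$ and $\alpha_2\beta_1$, and leaves the arcs from the other marks unchanged.

The part of $\Lambda$ up to $v$ is the loop erasure of $\alpha_1$. Its vertices before $v$ are avoided by $\beta_1$, since $v$ is not erased. They are avoided by $\gamma_2$, by the choice of $v$. Hence the loop erasure of $\alpha_1\beta_2$ begins with the same part, and the same vertex $v$ is chosen in the new configuration. We have defined a measure-preserving involution on an event of probability $1-o(1)$.

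This involution composes the first-return permutation on $A$, and therefore the one on $\{a_1,\dots,a_q\}$, with the transposition $(a_1\,a_2)$. The argument applies to any pair of these edges. Every subsequential limit of the law of the first-return permutation is thus invariant under multiplication by all transpositions, so it is uniform. \qed

\end{document}
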